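\documentclass{amsart}
\usepackage{amssymb}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\norm}{Norm}
\DeclareMathOperator{\ord}{\upsilon}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\mP}{\mathfrak P}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\newcommand{\saw}[1]{\left(\!\left(#1\right)\!\right)}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}

\begin{document}

\title[Asymptotic Fermat and exceptional units]{The Asymptotic Fermat's Last Theorem for Totally Real Fields with Exceptional Units}
\author{Claude}
\date{Autonomous unpublished manuscript}

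\begin{abstract}
The criterion of Freitas and Siksek for the asymptotic Fermat's Last Theorem over a totally real field $K$ fails whenever $1$ is a sum of two units of $K$. We strengthen the criterion, and remove this obstruction for all fields of odd degree. In particular, the asymptotic Fermat's Last Theorem holds over every totally real field having odd degree, odd narrow class number and a single prime above $2$, and over every layer of the cyclotomic $\Z_3$-extension of $\Q$. The new ingredient is a $2$-adic restriction on the points of bounded degree on Fermat curves, valid over all number fields. Its proof combines quadratic reciprocity, the large sieve and modular units.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Historical background}
Let $K$ be a totally real field. The \textbf{asymptotic Fermat's Last Theorem over $K$} asserts that, for all sufficiently large primes $p$, the equation
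\begin{equation}\label{eqn:Fermat}
a^p+b^p+c^p=0
\end{equation}
has no solution in $K$ with $abc\ne0$. The case $K=\Q$ is contained in the work of Wiles \cite{Wiles}, and $K=\Q(\sqrt2)$ was settled by Jarvis and Meekin \cite{JM}. Freitas and Siksek \cite[Theorem 3]{FS} gave a criterion for general $K$, in terms of an $S$-unit equation, and verified it for five-sixths of real quadratic fields. Freitas and Kraus \cite{FK} have recently raised this proportion to $1$ by bypassing the Eichler--Shimura conjecture. In higher degree, Freitas, Kraus and Siksek verified the criterion when $2$ is totally ramified and the narrow class number is odd \cite{FKS1}, and for the layers of the cyclotomic $\Z_\ell$-extension of $\Q$ when $\ell\ge5$ is not a Wieferich prime \cite{FKS2}.

None of these fields contains an \textbf{exceptional unit}, that is, a unit $\lambda$ for which $1-\lambda$ is also a unit. The criterion never holds in the presence of such a unit. Thus it does not apply even to $\Q(\zeta_7)^+$ and $\Q(\zeta_9)^+$, the two totally real cubic fields of smallest discriminant.

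\subsection{Our results}
\begin{thm}\label{thm:odd}
Let $K$ be a totally real field of odd degree $n$ with exactly one prime above $2$. Suppose that one of the following holds:
\begin{enumerate}
\item[(i)] the narrow class number of $K$ is odd;
\item[(ii)] some odd prime $\ell$ with $\gcd(n,\ell-1)=1$ is totally ramified in $K$;
\item[(iii)] every prime of $K$ above $3$ has residual degree $1$.
\end{enumerate}
Then the asymptotic Fermat's Last Theorem holds over $K$.
\end{thm}

\begin{cor}\label{cor:examples}
The asymptotic Fermat's Last Theorem holds over the following fields, each of which contains exceptional units:
\begin{enumerate}
\item[(a)] all layers, other than $\Q$, of the cyclotomic $\Z_3$-extension of $\Q$;
\item[(b)] $\Q(\zeta_\ell)^+$ for $\ell=7$, $11$, $19$, $23$;
\item[(c)] the cubic fields defined by $X^3-tX^2-(t+3)X-1$ with $t\in9\Z$.
\end{enumerate}
\end{cor}

For the general criterion we need some notation. Let $S$ be the set of primes of $K$ above $2$, and write $f_\mP$ for the residual degree of $\mP\in S$. Put
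\begin{gather*}
T=\{\mP\in S: f_\mP=1\},\qquad U=\{\mP\in S:3\nmid\ord_\mP(2)\},\\
S_{\rm odd}=\{\mP\in S:[K_\mP:\Q_2]\text{ is odd}\},\\
T^+=T\cup\{\mP\in S_{\rm odd}:\gcd(f_\mP,f_{\mP'})=1\text{ for all }\mP'\in S_{\rm odd}\setminus\{\mP\}\}.
\end{gather*}
To a solution of the $S$-unit equation
\begin{equation}\label{eqn:sunit}
\lambda+\mu=1,\qquad\lambda,\mu\in\OO_S^*,
\end{equation}
we attach the set
\[
S(\lambda,\mu)=\{\mP\in S:\max\{|\ord_\mP(\lambda)|,|\ord_\mP(\mu)|\}\le4\ord_\mP(2)\}.
\]

\begin{thm}\label{thm:criterion}
Let $K$ be totally real. Assume that $[K:\Q]$ is odd, or that $T^+\neq\emptyset$, or that the Eichler--Shimura conjecture \cite[Conjecture 1]{FS} holds for $K$. Suppose that each solution to \eqref{eqn:sunit} satisfies one of the following:
\begin{enumerate}
\item[(A)] $S(\lambda,\mu)$ contains a prime of $T^+$;
\item[(B)] $S(\lambda,\mu)$ contains a prime $\mP\in U$ with $\ord_\mP(\lambda\mu)\equiv\ord_\mP(2)\pmod3$;
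\item[(C)] $S(\lambda,\mu)$ contains an odd number of primes of $S_{\rm odd}$.
\end{enumerate}
Then the asymptotic Fermat's Last Theorem holds over $K$.
\end{thm}

The criterion of Freitas and Siksek is obtained from this by replacing $T^+$ with $T$ and deleting (C). If $[K:\Q]$ is odd then every solution with $S(\lambda,\mu)=S$ satisfies (C), and in particular so does every solution in units.

Both theorems rest on the following result, whose proof does not involve elliptic curves.

\begin{thm}\label{thm:parity}
For every $n\ge1$ there is a constant $C_n$ with the following property. Let $K$ be any number field of degree $n$, let $p>C_n$ be prime, and let $x,y\in K^*$ satisfy $x^p+y^p=1$. Then for each $t\in\overline{\F}_2\setminus\F_4$, the number of embeddings $K\hookrightarrow\overline{\Q}_2$ under which $x^p$ is integral and reduces to $t$ is even.
\end{thm}

Thus, for $n$ odd and $p>C_n$, the coordinates of a solution to \eqref{eqn:Fermat} must have unequal valuations at some prime above $2$, just as they do over $\Q$.

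Two limitations should be noted.
\begin{itemize}
\item The constants are ineffective, because we compare solutions having two different exponents.
\item The asymptotic Fermat's Last Theorem is expected for all totally real fields, and we do not prove this. Theorem~\ref{thm:criterion} does not eliminate solutions to \eqref{eqn:sunit} with $S(\lambda,\mu)=\emptyset$, and it gives nothing new for quadratic fields.
\end{itemize}

\subsection{Limitations of the earlier strategies}
An exceptional unit is a solution to the Fermat equation with exponent $1$. Its Frey curve has potentially good reduction everywhere, and the corresponding newform survives the image of inertia comparisons of \cite{FS}. To get past it we need an argument that distinguishes a large prime $p$ from $1$.

Quadratic reciprocity was applied to the Fermat equation by Terjanian \cite{Terjanian}, and was combined with the modular method by Chen and Siksek \cite{CS}. Chen, Efemwonkieke and Sun \cite{CES} used it over $\Q(\sqrt5)$, which has exceptional units, to exclude certain congruence classes of exponents. Each of their constraints depends on $p$ only through its class modulo a fixed integer, and is satisfied when $p=1$. Finitely many constraints of this kind therefore leave a positive proportion of the primes untouched.

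\subsection{Our approach}
We use a family of constraints that grows with $p$. Let $\zeta$ be a primitive $p$-th root of unity. For every $r\in\F_p^*$, the Hilbert symbol $(\zeta-x,\zeta^r-y)$ is trivial away from $2$. We compute it above $2$, and find that the reciprocity law prescribes the parity of a generalized Dedekind sum with argument $r/p$. These sums are periods of the logarithm of a modular unit, and there are only finitely many possibilities for this unit as $p$ varies.

If infinitely many exponents occur, then two of them, $p$ and $p'$, are congruent modulo all small integers. Let $q$ be the first prime, apart from $p$ and $p'$, modulo which they differ. Using products of the primes below $q$, we show that the parity of the periods is unchanged by a translation $z\mapsto z+u/q$. The quotient of the modular unit by its translate is then a square, and its Fourier expansion shows this to be impossible.

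\subsection{Relation to other work}
Up to roots of unity, our symbols are the translates of the element $\{1-x,1-y\}$ in $K_2$ of the Fermat curve, studied by Ross \cite{Ross} in connection with regulators. The use of bounded denominators to decide whether a modular unit is a square goes back to Kubert and Lang; see \cite{Kubert}. Subgroups generated by matrices with a prescribed entry also arise in the study of converse theorems \cite{Bettin}. We apply the large sieve in the manner of Linnik's work on the least quadratic non-residue. The deduction of Theorem~\ref{thm:odd} from Theorem~\ref{thm:criterion} uses arguments from \cite{FKS1} and \cite{FKS2}.

\subsection{Notational conventions}
We write $\Z_{(2)}$ for the ring of rationals with odd denominator, $\Phi_m$ for the $m$-th cyclotomic polynomial, $\zeta_m=e^{2\pi i/m}$, and $\Gamma(L)$ for the principal congruence subgroup of $\SL_2(\Z)$. The sawtooth function is $\saw{t}=\{t\}-1/2$ for $t\notin\Z$ and $0$ for $t\in\Z$, and $P_2(t)=\{t\}^2-\{t\}+1/6$. Roots of unity of odd order in $\overline{\Q}_2$ are identified with their images in $\overline{\F}_2$.

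\section{Theoretical Background}

\subsection{Hilbert symbols}
For a finite \'etale $\Q_2$-algebra $A$ and $u,v\in A^*$, let $(u,v)_A$ be the product of the quadratic Hilbert symbols over the factors of $A$. We use the following facts \cite[Chapter XIV]{Serre}. The symbol is symmetric, bimultiplicative and invariant under automorphisms of $A$. It satisfies $(u,-u)=(u,1-u)=1$, and hence
\begin{equation}\label{eqn:sum}
(u,v)=(-uv,u+v)\qquad\text{if }u+v\in A^*.
\end{equation}
If $B/A$ is finite \'etale, $u\in A^*$ and $v\in B^*$, we have the \textbf{projection formula} $(u,v)_B=(u,\norm_{B/A}v)_A$. Roots of unity of odd order, and units congruent to $1$ modulo $8$, are squares. In an unramified extension of $\Q_2$,
\begin{equation}\label{eqn:four}
(u,1+4a)=(-1)^{\ord(u)\Tr(a)}
\end{equation}
for integral $a$, where $\Tr$ is the trace from the residue field to $\F_2$.

\subsection{Modular units}
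Fix $L\geq 2$ and put $w=e^{2\pi iz/L}$. For non-zero $(g,h)\in(\Z/L\Z)^2$ let
\[
\ell_{g,h}(z)=\kappa_{g,h}+\pi iP_2(g/L)z+\sum_{\substack{m>0\\m\equiv g}}\log(1-\zeta_L^hw^m)+\sum_{\substack{m>0\\m\equiv-g}}\log(1-\zeta_L^{-h}w^m),
\]
where $\kappa_{0,h}=\log|1-\zeta_L^h|$ and $\kappa_{g,h}=0$ for $g\ne0$. These are the logarithms of the generalized Dedekind eta functions.

\begin{thm}[{\cite[Chapter VIII]{Schoeneberg}}]\label{thm:eta}
For $\gamma=\mat abcd\in\SL_2(\Z)$, the difference $\ell_{g,h}(\gamma z)-\ell_{(g,h)\gamma}(z)$ is a constant in $\pi i\Q$. If $c>0$ it equals
\[
\pi i\left(\frac acP_2\Big(\frac gL\Big)+\frac dcP_2\Big(\frac{ag+ch}L\Big)-2\sum_{\substack{m\bmod cL\\m\equiv g\ (L)}}\saw{\frac m{cL}}\saw{\frac{am+ch}{cL}}\right).
\]
\end{thm}

\begin{lem}\label{lem:denominators}
Let $V=1+\sum_{m\ge1}v_mw^m$ be a modular function for a congruence subgroup, holomorphic on the upper half-plane. If the coefficients of $V^2$ lie in the ring of integers of a number field, then so do those of $V$.
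\end{lem}
\begin{proof}
The $v_m$ lie in that field. The product of $V$ with a power of the discriminant form is a cusp form, so the $v_m$ have bounded denominators \cite[Theorem 3.52]{Shimura}. Now apply Gauss's lemma.
\end{proof}

\subsection{Three analytic estimates}
We need the following.
\begin{enumerate}
\item[(E1)] (The large sieve, \cite[Theorem 7.13]{IK}.) Summing over the primitive Dirichlet characters of conductor at most $Q$,
\[
\sum_\chi\Big|\sum_{m\le X}a_m\chi(m)\Big|^2\le(X+Q^2)\sum_{m\le X}|a_m|^2.
\]
\item[(E2)] (Iwaniec \cite{Iwaniec}.) Given one residue class modulo each of $k\ge2$ distinct primes, there is a non-negative integer $\ll(k\log k)^2$ lying in none of them.
\item[(E3)] There is an absolute integer $C_0$ such that, for $M\ge2$, the group $\Gamma(M)$ is generated by matrices with entries of absolute value at most $M^{C_0}$.
\end{enumerate}
For (E3), recall that by Selberg's theorem the Cayley graphs of $\SL_2(\Z/M\Z)$, with respect to fixed generators of $\SL_2(\Z)$, are expanders \cite[Section 4.4]{Lubotzky}. Their diameter is therefore $O(\log M)$, and so is the length of the Schreier generators of $\Gamma(M)$ formed from shortest coset representatives.

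\section{Computations}\label{sec:comp}
In this section and the next, $K$ is a number field of degree $n$, $p>\max\{2^n,3n\}$ is prime, and $x,y\in K^*$ satisfy $x^p+y^p=1$. We write $\lambda=x^p$ and $\mu=y^p$. A prime $\mP\in S$ is \textbf{non-degenerate} if $x$ and $y$ are both units at $\mP$, and \textbf{degenerate} otherwise.

\subsection{Behaviour away from $2$}
Let $W=\Q_2[\zeta]/(\Phi_p(\zeta))$. For $r\in\F_p^*$ and $\mP\in S$ put
\[
\varepsilon_\mP(r)=(\zeta-x,\ \zeta^r-y)_{K_\mP\otimes W}.
\]

\begin{lem}\label{lem:reciprocity}
$\prod_{\mP\in S}\varepsilon_\mP(r)=1$.
\end{lem}
\begin{proof}
The factors of $K[\zeta]/(\Phi_p(\zeta))$ are totally complex. By Hilbert reciprocity it is enough to show that the symbol is trivial at their odd primes. Fix such a prime, and suppose first that $x$ and $y$ are integral there. The symbol is trivial if both entries are units. If $x\equiv\zeta$ then $y\equiv0$, so $\zeta^r-y$ is a square, and the case $y\equiv\zeta^r$ is symmetric.

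Otherwise $x$ and $y$ both have negative valuation, and the symbol equals $(-x,-y)$. Since $(-y/x)^p=1-x^{-p}$ is a square, so is $-y/x$. Hence $(-x,-y)=(-x,x)=1$.
\end{proof}

\subsection{Unramified symbols}
Let $\OO$ be the ring of integers of a finite unramified extension of $\Q_2$, with Frobenius $\sigma$. For $u\in\OO$ let $\delta u$ be the class of $(u^2-\sigma u)/2$ modulo $2$. Then
\[
\delta(uv)=u^2\delta v+v^2\delta u,\qquad\delta(1-u)=\delta u+u+u^2.
\]
Thus $\Lambda(u)=\delta u/u^2$ is a homomorphism $\OO^*\to\OO/2\OO$. It kills the roots of unity of odd order, and $\Lambda(1+2a)=a^2$.

\begin{lem}\label{lem:unram}
\begin{enumerate}
\item[(i)] If $u,v\in\OO^*$ then $(u,v)=(-1)^{\Tr(\Lambda(u)\Lambda(v))}$.
\item[(ii)] If $a,b\in\OO$, $a\neq0$ and $1-ab\in\OO^*$, then $(a,1-ab)=(-1)^{\Tr(\delta a\,\delta b/(1+ab)^2)}$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i) we may take $u=1+2a$ and $v=1+2b$ with $a\ne0$. By \eqref{eqn:sum},
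\[
(u,v)=(u,-2av)=(2auv,1-4ab),
\]
and this is $(-1)^{\Tr(ab)}=(-1)^{\Tr(a^2b^2)}$ by \eqref{eqn:four}. If $a$ is a unit, (ii) follows from (i) and the identity
\begin{equation}\label{eqn:AS}
\Lambda(a)\Lambda(1-ab)=\frac{\delta a\,\delta b}{(1+ab)^2}+G^2+G,\qquad G=\frac{b\,\delta a}{a(1+ab)}.
\end{equation}
If $b$ is a unit, use $(a,1-ab)=(b,1-ab)$. If neither is a unit, use \eqref{eqn:four} and $\delta(2c)=c^2$.
\end{proof}

For $R$ in the localization of $\Z_2[X,Y]$ at $(2)$, we similarly define $\delta R\in\F_2(X,Y)$ as the class of $(R^2-R(X^2,Y^2))/2$, and put $\Lambda(R)=\delta R/R^2$ if $R$ is a unit. The same identities hold, and the two definitions agree when $X$ and $Y$ are specialized to roots of unity of odd order.

\subsection{Degenerate primes}
Let $\cX_p\subset\F_p^*$ consist of the classes $\pm i/j$ with $1\le i,j\le2n$. It has at most $8n^2$ elements.

\begin{lem}\label{lem:degenerate}
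If $\mP$ is degenerate then $\varepsilon_\mP(r)\varepsilon_\mP(-r)$ is independent of $r\in\F_p^*\setminus\cX_p$.
\end{lem}
\begin{proof}
By our lower bound on $p$, a unit of $K_\mP$ whose $p$-th power is $1$ modulo $\mP^p$ is itself $1$ modulo $8$. Note also that $(\zeta-1)(\zeta^{-1}-1)$ is $-1$ times a square.

If $\ord_\mP(x)>0$ then $y\equiv1\pmod8$, so $\varepsilon_\mP(r)\varepsilon_\mP(-r)=(\zeta-x,-1)$. If $\ord_\mP(y)>0$ then $x\equiv1\pmod 8$. Applying $\zeta\mapsto\zeta^{-1}$ to $\varepsilon_\mP(-r)$, we find that the product is $(-1,\zeta^r-y)=(-1,\zeta-y)$.

In the remaining case $\xi=1/x$ has positive valuation and $-y/x\equiv1\pmod8$. Put $X=\zeta$ and $Y=\zeta^r$. As $r\ne1$, the sum $X+Y$ is a unit, and as $X$ and $Y$ are squares,
\[
\varepsilon_\mP(r)=\bigl(-\xi(1-X\xi),\,\xi(1+Y\xi)\bigr)=\bigl(Y(1-X\xi),\,X(1+Y\xi)\bigr).
\]
Let $m=[K_\mP:\Q_2]$. The norm of $1-X\xi$ is $1+2g(X)$, with $g\in\Z_2[X]$ of degree at most $m$. By \eqref{eqn:sum}, the projection formula and Lemma~\ref{lem:unram}(i), we have $\varepsilon_\mP(r)=(-1)^e$, where
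\[
e=\sum_{\zeta\ne1}\left(\frac{mXY}{(X+Y)^2}+XY\Big(\frac{g(X)+g(Y)}{X+Y}\Big)^2\right)
\]
and $\zeta$ runs over the primitive $p$-th roots of unity in $\overline\F_2$. The first term is a function of $Y/X=\zeta^{r-1}$, so its sum does not depend on $r$. The second is a sum of monomials $X^iY^j$ with $1\le i,j\le2n$, and each of these sums to $1$ when $r\notin\cX_p$.
\end{proof}

\subsection{Non-degenerate primes}
Let $A$ be the product of the $K_\mP$ over the non-degenerate $\mP$; we assume that there is at least one. Put
\[
f(X)=\norm_{A/\Q_2}(X-\lambda)\in\Z_2[X],\qquad f^*(Y)=f(1-Y),\qquad C=X+Y-1.
\]
Neither $0$ nor $1$ is a root of $f$ or $f^*$ modulo $2$. We have $\delta C=(1+X)(1+Y)$. Define $H\in\F_2(X,Y)$ by
\begin{equation}\label{eqn:H}
H=\Lambda(C)\bigl(\Lambda(f(X))+\Lambda(f^*(Y))\bigr)+G_0^2+G_0,\qquad G_0=\frac{X(1+X)f'(X)}{Cf(X)}.
\end{equation}
This function depends only on $f$ modulo $4$.

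\begin{lem}\label{lem:H}
The poles of $H$ on $\mathbb P^1\times\mathbb P^1$ lie on $f(X)f^*(Y)=0$. If $X,Y$ are roots of unity of odd order in a finite unramified extension $k/\Q_2$, and $f(X)f^*(Y)$ is a unit, then
\[
(X-\lambda,Y-\mu)_{A\otimes k}=(-1)^{\Tr H(X,Y)}.
\]
\end{lem}
\begin{proof}
The quotient $R=(f^*(Y)-f(X))/C$ is a polynomial. With $\rho=R/f^*(Y)$ we have $1-C\rho=f(X)/f^*(Y)$. By \eqref{eqn:AS},
\begin{equation}\label{eqn:H2}
H=\frac{\delta C\,\delta\rho}{(1+C\rho)^2}+(G+G_0)^2+(G+G_0),\qquad G=\frac{R\,\delta C}{Cf(X)}.
\end{equation}
Modulo $(2,C)$ we have $R\,\delta C\equiv X(1+X)f'(X)$, so $G+G_0\in\F_2[X,Y,1/f(X)]$. Thus \eqref{eqn:H2} confines the finite poles of $H$ as claimed, while \eqref{eqn:H} shows that there is no pole along $X=\infty$ or $Y=\infty$.

Two roots of unity of odd order cannot have sum $1$, so $C\neq0$ in $k$. By \eqref{eqn:sum} and the projection formula, the symbol equals $(f(X)f^*(Y),C)_k=(C,1-C\rho)_k$. Now use Lemma~\ref{lem:unram}(ii) and \eqref{eqn:H2}.
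\end{proof}

Expand $H=\sum_{i\ge0}H_i(Y)X^i=\sum_{i,j\ge0}c(i,j)X^iY^j$. For $s\in\overline\F_2$ let $\nu(s)\ge0$ be the order of the pole of $\Lambda(f^*)$ at $s$.

\begin{lem}\label{lem:poles}
\begin{enumerate}
\item[(i)] If $s$ is a root of odd multiplicity of $f^*$ modulo $2$, then $\nu(s)>0$.
\item[(ii)] Each $H_i$ has a pole of order at most $\nu(s)$ at $s$. If $\nu(s)>0$ and $i$ is odd, the coefficient of $(Y-s)^{-\nu(s)}$ in $H_i$ is $\kappa_s(1+s)^{-i}$, where $\kappa_s\ne0$ does not depend on $i$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $g$ be the logarithmic derivative of $f^*$ modulo $2$. The derivative of $\Lambda(f^*)$ is $g+Yg^2$, which has a double pole at a root of odd multiplicity. This proves (i).

For (ii) we may assume, by Lemma~\ref{lem:H}, that $f^*(s)=0$, so that $s\ne1$. When $\Lambda(C)$ and $G_0$ are expanded in powers of $X$, their coefficients are regular away from $Y=1$. The polar part at $s$ therefore comes from $\Lambda(C)\Lambda(f^*)$. With $t=1+s$, the value of $\Lambda(C)$ at $Y=s$ is $t(1+X)/(X+t)^2$, and for odd $i$ the coefficient of $X^i$ in this is $t^{-i}$.
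\end{proof}

\section{From Hilbert Symbols to Dedekind Sums}\label{sec:Dedekind}
We first lift $c$ to characteristic $0$, making choices that depend only on $f$ modulo $4$. Let $N$ be an odd integer such that the roots of $f$ and $f^*$ in $\overline\F_2$ are $N$-th roots of unity. Let $L_2\ge2$ be a power of $2$ exceeding the orders of the poles of $H$, and put $L=L_2N$. By Lemma~\ref{lem:H}, $(1-X^L)(1-Y^L)H$ is a polynomial of degree at most $L$ in each variable. Hence $c(i,j)$, for $i,j\ge1$, is periodic modulo $L$. We now regard it as a function on $(\Z/L\Z)^2$.

For $M\mid N$ let $e_M$ be the projector, on functions on $\Z/L\Z$, onto the span of the characters whose order has odd part $M$. The operator $Ne_M$ is defined over $\Z$, so $e_M$ makes sense modulo $2$. Let $c_M$ be the result of applying $e_M$ to $c$ in the second variable. Then $\sum_{j\ge1}c_M(i,j)Y^j$ has the same polar parts as $H_i$ at the elements of order $M$, and no other poles. Let $\nu_M$ be the maximum of $\nu(s)$ over the elements $s$ of order $M$. If $\nu_M=0$ then $c_M=0$. Otherwise $c_M$ is periodic in the second variable modulo $2^{k_M}M$, where $k_M\ge0$ is least with $2^{k_M}\ge\nu_M$. As $H$ has no pole along $X=1$ or $Y=1$, the projector $e_1$ kills $c$ in either variable.

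Lift each non-zero $c_M$ to a $\Z$-valued function with the same periods. Apply $N(1-e_1)$ in the first variable and $Ne_M$ in the second, and call the result $\tilde c_M$. Then $\tilde c=\sum\tilde c_M$ is a $\Z$-valued lift of $c$, and
\begin{equation}\label{eqn:meanzero}
\text{in either variable, $\tilde c$ sums to zero over each class modulo $L_2$.}
\end{equation}
Suppose $p\nmid L$, and let $\bar p$ be the inverse of $p$ modulo $L$. Put
\[
D_p(r)=\sum_{\substack{i,j\bmod Lp\\i+rj\equiv0\ (p)}}\tilde c(\bar pi,\bar pj)\saw{\frac i{Lp}}\saw{\frac j{Lp}}.
\]

\begin{lem}\label{lem:Dedekind}
The class of $D_p(r)+D_p(-r)$ in $\Q/2\Z_{(2)}$ is independent of $r\in\F_p^*\setminus\cX_p$.
\end{lem}
\begin{proof}
In this proof, \emph{constant} means independent of $r\in\F_p^*$. Choose $m>0$, prime to $p$, with $pm\equiv1$ modulo both $L$ and the exponent of $(\OO_A/8\OO_A)^*$. Then $m$ is odd, and $x\equiv\lambda^m$, $y\equiv\mu^m\pmod8$ in $A$. Let $W'=W[\theta_1,\theta_2]/(\theta_1^m-1,\theta_2^m-1)$. Applying $\zeta\mapsto\zeta^m$, and then the projection formula twice, gives
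\[
(\zeta-x,\zeta^r-y)_{A\otimes W}=(\zeta^m-\lambda^m,\zeta^{rm}-\mu^m)_{A\otimes W}=(\theta_1\zeta-\lambda,\theta_2\zeta^r-\mu)_{A\otimes W'}.
\]
Let $G_r$ be the group of pairs $(\theta_1\zeta,\theta_2\zeta^r)$ with $\theta_1^m=\theta_2^m=\zeta^p=1$. Its order $m^2p$ is prime to $L$, so $f(X)f^*(Y)$ is a unit on $G_r$. By Lemma~\ref{lem:H}, the symbol above is $(-1)^{\sum_{G_r}H}$, up to a constant sign coming from the terms with $\zeta=1$.

Let $\tilde H=\sum_{i,j\ge1}\tilde c(i,j)X^iY^j$. By \eqref{eqn:meanzero}, this is an element of $\Z[X,Y]$ divided by $Q(X)Q(Y)$, where $Q(X)=(1-X^L)/(1-X^{L_2})$. The denominator is a $2$-adic unit on $G_r$. The reduction of $\tilde H$ differs from $H$ by a function of $X$ plus a function of $Y$. Hence $\sum_{G_r}\tilde H\equiv\sum_{G_r}H+\text{constant}\pmod2$.

Let $\psi(i,j)=\tilde c(\bar pi,\bar pj)$ if $p\mid i+rj$, and $\psi(i,j)=0$ otherwise. This function has period $Lp$ and mean zero in each variable. The monomials that are trivial on $G_r$ are the $X^{mi}Y^{mj}$ with $p\mid i+rj$, so
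\[
\frac1{m^2p}\sum_{G_r}\tilde H=\lim_{u,v\to1^-}\sum_{i,j\ge1}\psi(i,j)u^iv^j=\sum_{i,j=1}^{Lp}\psi(i,j)\Big(\frac i{Lp}-\frac12\Big)\Big(\frac j{Lp}-\frac12\Big).
\]
The last sum differs from $D_p(r)$ only in terms where $p$ divides both $i$ and $j$, and these are constant. The result follows from Lemmas~\ref{lem:reciprocity} and~\ref{lem:degenerate}.
\end{proof}

\section{Matrices with a Prime Entry}
This section is independent of the Fermat equation. Its purpose is to prove the following.

\begin{thm}\label{thm:rigid}
Let $\Psi$ be a homomorphism with finite image from $\Gamma(L)$ to an abelian group. Let $\cC$ be a coset of $\Gamma(L)$ in $\SL_2(\Z)$, and let $\Theta$ be a function on $\cC$ satisfying $\Theta(\gamma'\gamma)=\Psi(\gamma')+\Theta(\gamma)$ for $\gamma'\in\Gamma(L)$. Let $R\ge1$. Suppose that infinitely many primes $p$ have the following properties:
\begin{enumerate}
\item[(a)] $p$ is the lower left entry of some element of $\cC$;
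\item[(b)] for some set $\cX_p\subset\F_p^*$ with at most $R$ elements, $\Theta$ is constant on the matrices $\mat abpd\in\cC$ with $a\bmod p\notin\cX_p$.
\end{enumerate}
Then there are arbitrarily large primes $q$, each with an integer $u\in L\Z$ prime to $q$, such that $\tau=\mat1{u/q}01$ satisfies $\Psi(\tau^{-1}\gamma\tau)=\Psi(\gamma)$ for all $\gamma$ in some congruence subgroup.
\end{thm}

\subsection{Products of primes in residue classes}
\begin{lem}\label{lem:cover}
For each integer $B\ge1$ there is an integer $k(B)\ge2$ such that the following holds for all large $Y$. Let $M_0\le Y^B$ be a positive integer, and let $\cA$ be a set of at least $Y/(\log Y)^2$ primes $\le Y$, none dividing $M_0$. Then there are a class $\alpha\in(\Z/M_0\Z)^*$ and a set $\cR$ of at most $Y^{1/2}$ primes with this property. If $M\le Y^B$ is prime to $M_0$ and has no prime factor in $\cA\cup\cR$, then every class in $(\Z/M\Z)^*$ contains a product of $k(B)$ distinct elements of $\cA$ that is congruent to $\alpha$ modulo $M_0$.
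\end{lem}
\begin{proof}
Put $j=4B$, $\eta=1/(12j)$ and $k=k(B)=24jB+1$. Choose disjoint subsets $\cA_1,\dots,\cA_k$ of $\cA$ of a common size $Z\ge Y^{1-\eta}$, and let $S_i(\chi)=\sum_{\ell\in\cA_i}\chi(\ell)$. Call a primitive character of conductor at most $Y^{2B}$ \emph{bad} if $|S_i(\chi)|>ZY^{-\eta}$ for some $i$. Applying (E1) to $S_i(\chi)^j$ gives $\sum_\chi|S_i(\chi)|^{2j}\le2\,j!\,Y^jZ^j$. The number of bad characters is thus at most $2k\,j!\,Y^{3j\eta}=2k\,j!\,Y^{1/4}$. Let $\cR$ be the set of prime factors of their conductors.

Choose $\alpha$ so that at least $Z^k/M_0$ tuples in $\cA_1\times\dots\times\cA_k$ have product $\alpha$ modulo $M_0$. We use the characters modulo $M_0M$ to count those whose product also lies in a given reduced class modulo $M$. The characters defined modulo $M_0$ contribute at least $Z^k/(M_0M)$. Any other character has conductor divisible by a prime factor of $M$, so is not induced by a bad character. The count is therefore at least $Z^k(Y^{-2B}-Y^{-k\eta})>0$.
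\end{proof}

\subsection{Proof of Theorem~\ref{thm:rigid}}
Multiply $L$ by the order of the image of $\Psi$, and pass to a suitable subcoset and an infinite subset of the primes. We may then assume that $\Psi$ kills every unipotent element of $\Gamma(L)$, and that the constant in (b) is the same for all $p$. Let $(a_0,c_0)$ be the first column of an element of $\cC$; our primes are all congruent to $c_0$ modulo $L$.

A primitive vector $v\equiv(0,1)\pmod L$ is the bottom row of some $\gamma_1\in\Gamma(L)$, unique up to a unipotent factor on the left. Put $\psi(v)=\Psi(\gamma_1)$. Then $\psi(v\gamma)=\psi(v)+\Psi(\gamma)$ for $\gamma\in\Gamma(L)$.

\medskip\noindent\textbf{Step 1: comparing two primes.}
Fix primes $\ell_0\equiv1$ and $\ell_1\equiv c_0\pmod L$. Let $Y_0$ be a large integer, and choose two of our primes $p\neq p'$, both greater than $Y_0$, such that $Y_0!$ divides $\Delta=p'-p$. Let $q>Y_0$ be the least prime not dividing $\Delta pp'$.

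Suppose that $m=Lqm_0$, $n$ and $d$ are integers satisfying
\begin{equation}\label{eqn:admissible}
\begin{gathered}
L^2m_0n\mid\Delta,\qquad n\equiv c_0\pmod L,\qquad nd\equiv p-ma_0\pmod{Lm},\\
-n/m\bmod p\notin\cX_p,\qquad-n/m\bmod p'\notin\cX_{p'}.
\end{gathered}
\end{equation}
We claim that
\begin{equation}\label{eqn:shift}
\psi(m,d)=\psi(m,d+\Delta/n).
\end{equation}
As $mn$ is prime to $pp'$, both vectors are primitive, and they are the bottom rows of matrices $\gamma_1,\gamma_1'\in\Gamma(L)$. The vector $((p-nd)/m,\,n)$ is primitive and congruent to $(a_0,c_0)$ modulo $L$, so it is the first column of some $\gamma_2\in\cC$. The products $\gamma_1\gamma_2$ and $\gamma_1'\gamma_2$ have lower left entries $p$ and $p'$, and their upper left entries are congruent to $-n/m$ modulo $p$ and $p'$ respectively. Hence $\Theta(\gamma_1\gamma_2)=\Theta(\gamma_1'\gamma_2)$, which is \eqref{eqn:shift}.

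\medskip\noindent\textbf{Step 2: a supply of divisors of $\Delta$.}
Let $B=3C_0+14$, with $C_0$ as in (E3), and put $k_1=k(B)$ and $k_2=k(k_1)$. These are absolute constants. The order of $\ell_0$ modulo $p$ is large, so there is a character $\chi$ modulo $p$ with $\chi(\ell_0)=e^{2\pi i\vartheta}$ and $1/(6R)\le\vartheta\le1/(3R)$. Choose $\chi'$ modulo $p'$ in the same way. We give the unit circle total length $1$.

Consider the primes $\ell\equiv1\pmod L$ in $(q/2,q)$, other than $p$ and $p'$. They all divide $\Delta$. By the prime number theorem for progressions and the pigeonhole principle, they contain a subset $\cA$ of size $\gg_{L,R}q/\log q$ on which each of $\chi$, $\chi'$ takes values in an arc of length $1/(7R(k_1+k_2))$.

We use Lemma~\ref{lem:cover} twice, with $Y=q$ and $M_0=L^2q$. First apply it, with exponent $k_1$, to one half $\cA''$ of $\cA$, obtaining a class $\beta$ and a set $\cR''$. Then apply it, with exponent $B$, to $\cA'=\cA\setminus(\cA''\cup\cR'')$, obtaining a class $\alpha$ and a set $\cR'$. We take $0<\alpha<L^2q$.

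Let $m_0$ run over the products of $k_1$ elements of $\cA'$, and $n_1$ over the products of $k_2$ elements of $\cA''$. The values $\chi(-\ell_1n_1/(Lqm_0))$ lie in an arc of length $1/(7R)$. The translates of this arc by $\chi(\ell_0)^j$, for $0\le j\le2R$, are disjoint, so at most $R$ of them meet $\chi(\cX_p)$. The same holds for $p'$. We can therefore fix $n_0=\ell_1\ell_0^j$, with $j\le 2R$, so that the second line of \eqref{eqn:admissible} holds for all these $m_0$ and all $n=n_0n_1$.

\medskip\noindent\textbf{Step 3: the translation.}
Choose $u$ and $d_0$ with
\[
L\mid u,\qquad L\alpha n_0\beta u\equiv\Delta\pmod q,\qquad n_0\beta d_0\equiv p-Lq\alpha a_0\pmod{L^2q}.
\]
Then $q\nmid ud_0$ and $d_0\equiv1\pmod L$. Let $\tau=\mat1{u/q}01$ and $\Gamma'=\Gamma(L^2q^2)$. As $\tau^{-1}\Gamma'\tau\subset\Gamma(L)$, we may define
\[
\Psi'(\gamma)=\Psi(\tau^{-1}\gamma\tau)-\Psi(\gamma)\qquad(\gamma\in\Gamma').
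\]
This homomorphism kills the unipotent elements of $\Gamma'$. We must show that it is zero.

Let $\mathcal V$ be the set of primitive vectors congruent to $(Lq\alpha,d_0)$ modulo $L^2q^2$. For $v=(m,d)\in\mathcal V$, the vector $v\tau=(m,d+mu/q)$ is integral and congruent to $(0,1)$ modulo $L$. It is primitive, since its second entry is congruent to $d$ modulo $m/q$ and to $p'/(n_0\beta)$ modulo $q$. Put $h(v)=\psi(v\tau)-\psi(v)$. Then
\begin{equation}\label{eqn:h}
h(v\gamma)=h(v)+\Psi'(\gamma)\qquad(\gamma\in\Gamma').
\end{equation}
In particular, $h$ is unchanged if we add to one entry of $v$ a multiple of $L^2q^2$ times the other.

\medskip\noindent\textbf{Step 4: conclusion.}
Suppose $\Psi'\ne0$. The set $\mathcal V$ contains a vector with entries at most $q^6$. By (E3) and \eqref{eqn:h}, there is then some $(m,d)\in\mathcal V$ with $h(m,d)\ne0$ and $|m|,|d|\le q^{3C_0+7}$. By (E2) we may add $jL^2q^2m$ to $d$, with $0\le j\le q^3$, so that $d$ has no prime factor in $\cA'\cup\cR'$. Now $|d|\le q^B$, and $d$ is prime to $L^2q$.

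By the choice of $\alpha$ and $\cR'$, there is a product $m_0$ of $k_1$ distinct elements of $\cA'$ with $m_0\equiv\alpha\pmod{L^2q}$ and $m_0\equiv m/(Lq)\pmod d$. Then $Lqm_0\equiv m\pmod{L^2q^2d}$, so we may assume that $m=Lqm_0$.

The integer $m_0\le q^{k_1}$ is prime to $L^2q$ and has no prime factor in $\cA''\cup\cR''$. Hence there is a product $n_1$ of $k_2$ distinct elements of $\cA''$ with $n_1\equiv\beta\pmod{L^2q}$ and $n_0n_1d\equiv p\pmod{m_0}$. All of \eqref{eqn:admissible} now holds with $n=n_0n_1$.

Finally, $\Delta/n=mu_1/q$, where $u_1=\Delta/(Lm_0n)\equiv u\pmod{Lq}$. Thus $(m,d+\Delta/n)$ and $(m,d)\tau$ differ by a unipotent element of $\Gamma(L)$. So \eqref{eqn:shift} says that $h(m,d)=0$, a contradiction. \qed

\section{Proof of Theorem~\ref{thm:parity}}
Suppose that the conclusion fails, in degree $n$, for infinitely many primes $p$. Passing to an infinite subset, we may assume that the polynomial $f$ of Section~\ref{sec:comp} is the same modulo $4$ for all of them. Then so are $H$, $L$ and $\tilde c$, and we may also assume that the primes lie in a single reduced class modulo $L$.

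By hypothesis, $f$ modulo $2$ has a root outside $\F_4$ of odd multiplicity, and hence so does $f^*$. Let $M$ be the largest integer with $\nu_M>0$. By Lemma~\ref{lem:poles}(i),
\begin{equation}\label{eqn:M}
M>3.
\end{equation}
We write $k=k_M$ and $\theta=\zeta_{2^kM}$.

\subsection{A square root of a modular unit}
Put
\[
\phi(g,h)=\tilde c(\bar pg,h)-\tilde c(\bar pg,-h),\qquad F=\sum_{(g,h)\ne(0,0)}\phi(g,h)\ell_{g,h},
\]
and note that $\phi(0,0)=0$. Let $\cC$ be the set of matrices in $\SL_2(\Z)$ congruent to $\mat0{-\bar p}p0$ modulo $L$. The function $F^*=\sum\phi(g,h)\ell_{(g,h)\gamma}$ is the same for all $\gamma\in\cC$. By Theorem~\ref{thm:eta} we may define rational numbers
\[
\Psi(\gamma)=\frac{F(\gamma z)-F(z)}{2\pi i}\quad(\gamma\in\Gamma(L)),\qquad\Theta(\gamma)=\frac{F(\gamma z)-F^*(z)}{2\pi i}\quad(\gamma\in\cC).
\]
For $\gamma=\mat abpd\in\cC$, the terms involving $P_2$ in Theorem~\ref{thm:eta} cancel by \eqref{eqn:meanzero}. The pairs $(m,am+ph)$ run over all $(i,j)$ modulo $Lp$ with $j\equiv ai\pmod p$. It follows that
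\[
\Theta(\gamma)=-D_p(r)-D_p(-r),\qquad r\equiv-1/a\pmod p.
\]
As $\Gamma(L)$ is finitely generated, $\Psi$ has finite image in $\Q/2\Z_{(2)}$. By Lemma~\ref{lem:Dedekind}, Theorem~\ref{thm:rigid} applies to $\Psi$ and $\Theta$ modulo $2\Z_{(2)}$. It provides a prime $q\nmid L$ and an integer $u\in L\Z$, prime to $q$, such that the periods of
\[
E(z)=F(z-u/q)-F(z)
\]
on some congruence subgroup lie in $4\pi i\Z_{(2)}$. For a suitable odd integer $e$, the function $V=\exp(eE/2)$ is therefore invariant under that subgroup. A power of $V$ is a modular unit, so $V$ is meromorphic at the cusps.

Let $b_m$ be the coefficient of $w^m$ in $F$. Then
\[
E=\sum_{m\ge1}b_m(\xi^m-1)w^m,
\]
where $\xi$ is a primitive $q$-th root of unity. The product expansion shows that $V^2$ has coefficients in $\Z[\zeta_{Lq}]$. By Lemma~\ref{lem:denominators}, so does $V$.

\subsection{The Fourier coefficients}
For $i\in\Z/L\Z$ let
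\[
\begin{gathered}
a_M(i,h)=\tilde c_M(i,h)-\tilde c_M(i,-h)+\tilde c_M(-i,-h)-\tilde c_M(-i,h),\\
Q_i(Y)=\sum_{h=1}^{2^kM}a_M(i,h)Y^h.
\end{gathered}
\]

\begin{lem}\label{lem:coefficients}
If $i$ is prime to $L$ then $Q_i(\theta)\in2\Z[\theta]$.
\end{lem}
\begin{proof}
Let $\OO=\Z_{(2)}[\zeta_{Lq}]$ and $\cL=\log(1+w\OO[[w]])$. The group $\cL$ is stable under division by odd integers, by the binomial series, and under $w\mapsto\zeta_Nw$. Hence $E/2\in\cL$. Moreover, for $d\mid N$, an element of $\cL$ remains in $\cL$ if we keep only its terms $w^m$ with $d\mid m$. By inclusion--exclusion,
\[
E_1=\frac12\sum_{\gcd(m,N)=N/M}b_m(\xi^m-1)w^m\in\cL.
\]
Define $a_{M'}$ for each $M'$ with $\nu_{M'}>0$ as we did for $M$. Then
\[
b_m=-\sum_{M'}\ \sum_{ij=m}\frac1j\sum_{h\bmod L}a_{M'}(\bar pi,h)\zeta_L^{hj}.
\]
By the construction of $\tilde c_{M'}$, the inner sum vanishes unless the order of $\zeta_L^j$ has odd part $M'$ and divides $2^{k_{M'}}M'$. If $\gcd(m,N)=N/M$ this forces $M\mid M'$, so $M'=M$ by maximality, and $j$ is a multiple of $j_0=L/(2^kM)$. Thus $E_1$ is a power series in $w^{j_0}$, and for $l$ prime to $L$,
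\[
b_{j_0l}=-\sum_{ij=l}\frac1jQ_{\bar pi}(\theta^j).
\]
The logarithmic derivative of $\exp(E_1)$ with respect to $w^{j_0}$ has coefficients in $\OO$. If $l$ is prime to $Lq$, then $l$ and $\xi^{j_0l}-1$ are units of $\OO$, so $b_{j_0l}\in2\OO$.

Taking $l=1$ gives $Q_{\bar p}(\theta)\in2\OO$, and the same then holds for its conjugates. Taking $l$ prime now gives $Q_{\bar pl}(\theta)\in2\OO$. The lemma follows from Dirichlet's theorem.
\end{proof}

\subsection{The contradiction}
Let $i$ be prime to $L$. By Lemma~\ref{lem:coefficients}, $Q_i$ is divisible by $\Phi_{2^kM}$ modulo $2$. The latter is congruent to $\Phi_M$ if $k=0$, and to $\Phi_M^{2^{k-1}}$ otherwise. By the minimality of $k$, the reduction modulo $2$ of
\begin{equation}\label{eqn:generating}
\sum_{h\ge1}a_M(i,h)Y^h=\frac{Q_i(Y)}{1-Y^{2^kM}}
\end{equation}
has poles of order strictly less than $\nu_M$ at the elements of order $M$.

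Choose $s$ of order $M$ with $\nu(s)=\nu_M$, and put $t=1+s$ and $t'=1+s^{-1}$. Replacing $h$ by $-h$ in a periodic sequence changes its generating function by $Y\mapsto1/Y$, up to sign and an additive constant. So by Lemma~\ref{lem:poles}(ii), the vanishing of the coefficient of $(Y-s)^{-\nu_M}$ in \eqref{eqn:generating} says that
\[
\kappa_s(t^i+t^{-i})=\kappa'(t'^{\,i}+t'^{\,-i}),
\]
where $\kappa'\in\overline\F_2$ does not depend on $i$.

Let $z=t+t^{-1}$ and $z'=t'+t'^{-1}$. Taking $i\equiv1$ and $i\equiv2\pmod N$ gives $\kappa_sz=\kappa'z'$ and $\kappa_sz^2=\kappa'z'^2$. As $t\ne1$, we have $\kappa_sz\neq0$. Hence $z=z'$, and $t'=t^{\pm1}$. But $t'=t/s\ne t$, so $t^2=s$. This says that $s^2+s+1=0$, so $M=3$, contrary to \eqref{eqn:M}. \qed

\section{Proofs of Theorems~\ref{thm:odd} and~\ref{thm:criterion}}

\begin{lem}\label{lem:pairs}
In the situation of Theorem~\ref{thm:parity}, the number of non-degenerate primes in $S_{\rm odd}$ is even, and every prime in $T^+$ is degenerate.
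\end{lem}
\begin{proof}
Let $\mP\in S_{\rm odd}$ be non-degenerate, and let $t$ be the residue of $x^p$ at $\mP$. The degree $g$ of $t$ over $\F_2$ is odd, and $g>1$ as $t\ne0,1$. Thus $t\notin\F_4$. The number of embeddings in Theorem~\ref{thm:parity} is $\sum[K_{\mP'}:\Q_2]/g$, summed over the $\mP'$ at which the residue of $x^p$ is conjugate to $t$. So an even number of these $\mP'$ lie in $S_{\rm odd}$. All are non-degenerate, with residual degree divisible by $g$. This proves the first claim, and shows that $\mP\notin T^+$. Finally, the primes in $T$ are degenerate because their residue field is $\F_2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criterion}}
Let $(a,b,c)$ be a solution to \eqref{eqn:Fermat} with $abc\neq0$ and $p$ sufficiently large, scaled as in \cite[Lemma 3.2]{FS}. Put $x=-a/c$ and $y=-b/c$, and let $E$ be the Frey curve $Y^2=X(X-a^p)(X+b^p)$, with invariant $j$. If $\mP\in S$ is degenerate then $\ord_\mP(j)=8\ord_\mP(2)-2kp$ for some $k\ge1$. Otherwise $\ord_\mP(j)>0$. For any elliptic curve, $p$ divides the order of the image of the inertia group $I_\mP$ on the $p$-torsion precisely when the valuation of the $j$-invariant is negative and prime to $p$ \cite[Lemma 3.4]{FS}. Hence
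\begin{equation}\label{eqn:inertia}
\mP\text{ is degenerate}\iff p\mid\#\overline\rho_{E,p}(I_\mP).
\end{equation}

By \cite[Theorem 9]{FS} there is an elliptic curve $E'/K$, from a finite set depending only on $K$, with the following properties. It has full $2$-torsion and potentially good reduction outside $S$; it satisfies $\overline\rho_{E',p}\sim\overline\rho_{E,p}$; and for $\mP\in U$ its invariant $j'$ has $\ord_\mP(j')<0$ or $3\nmid\ord_\mP(j')$. That theorem is stated with the alternative $T\ne\emptyset$ where we have $T^+\ne\emptyset$. In the construction of $E'$, however, this alternative serves only to supply a potentially multiplicative prime $\mP\in S$ with $p\mid\#\overline\rho_{E,p}(I_\mP)$, to which \cite[Corollary 2.2]{FS} is applied. By Lemma~\ref{lem:pairs} and \eqref{eqn:inertia}, any $\mP\in T^+$ will do.

As in \cite[Section 5]{FS}, we have $j'=2^8(1-\lambda\mu)^3/(\lambda\mu)^2$ for some solution $(\lambda,\mu)$ to \eqref{eqn:sunit}. Let $\mP\in S$ and $m=\max\{|\ord_\mP(\lambda)|,|\ord_\mP(\mu)|\}$. If $m>0$ then $\ord_\mP(j')=8\ord_\mP(2)-2m$, and if $m=0$ then $\ord_\mP(j')>0$. So $S(\lambda,\mu)$ is the set of $\mP\in S$ with $\ord_\mP(j')\ge0$. Since $p$ is large, it divides no negative valuation of $j'$. By \eqref{eqn:inertia}, $S(\lambda,\mu)$ is therefore the set of non-degenerate primes, and Lemma~\ref{lem:pairs} excludes (A) and (C).

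A prime $\mP$ as in (B) has $m>0$ and $m\equiv\ord_\mP(\lambda\mu)\equiv\ord_\mP(2)\pmod 3$. Then $\ord_\mP(j')$ is non-negative and divisible by $3$, which is impossible for $\mP\in U$. \qed

\subsection{Proof of Theorem~\ref{thm:odd}}
Here $S=T^+=\{\mP\}$, and we verify (A). Suppose it fails. The equation \eqref{eqn:sunit} has finitely many solutions, so we may choose one for which $m=\max\{|\ord_\mP(\lambda)|,|\ord_\mP(\mu)|\}$ is maximal; then $m>4\ord_\mP(2)$. Using the substitutions $\lambda\mapsto1-\lambda$ and $\lambda\mapsto1/\lambda$, we may assume that $\ord_\mP(\lambda)=m$. Then $\mu$ is a unit congruent to $1$ modulo $16\mP$, and so $\norm_{K/\Q}(\mu)=1$.

In case (i), the extension $K(\sqrt\mu)/K$ is unramified at all finite primes, so $\mu=\epsilon^2$ for a unit $\epsilon$. The elements $1\pm\epsilon$ are $S$-units with sum $2$ and product $\lambda$. We may choose the sign of $\epsilon$ so that $\ord_\mP(1-\epsilon)=m-\ord_\mP(2)$. Then
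\[
\lambda'=-\frac{(1-\epsilon)^2}{4\epsilon},\qquad\mu'=\frac{(1+\epsilon)^2}{4\epsilon}
\]
is a solution to \eqref{eqn:sunit} with $\ord_\mP(\lambda')=2m-4\ord_\mP(2)>m$, a contradiction.

In case (ii), the residue $\bar\mu\in\F_\ell$ of $\mu$ at the prime above $\ell$ satisfies $\bar\mu^n=1$. Hence $\bar\mu=1$, which is impossible as $\lambda$ is an $S$-unit.

In case (iii), $\mu\equiv-1$ at every prime above $3$, so $\norm_{K/\Q}(\mu)\equiv(-1)^n\equiv-1\pmod3$. This is again a contradiction. \qed

\subsection{Proof of Corollary~\ref{cor:examples}}
All these fields are totally real of odd degree. In (a), the prime $2$ is inert because it is a primitive root modulo every power of $3$, and $3$ is totally ramified. In (b), the prime $2$ is inert because it generates $(\Z/\ell\Z)^*/\{\pm1\}$. The class numbers of the fields $\Q(\zeta_\ell)$ are $1$, $1$, $1$, $3$, and $\Q(\zeta_\ell)/\Q(\zeta_\ell)^+$ is ramified above $\ell$, so the narrow class numbers of the real subfields are odd. In (c), the polynomial $g$ is irreducible modulo $2$, and $g(X+1)$ is Eisenstein at $3$. Thus Theorem~\ref{thm:odd} applies in every case.

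As for the exceptional units, $g(0)=-1$ and $g(-1)=1$, so the negative of a root of $g$ is one. The case $t=0$ gives $\Q(\zeta_9)^+$, which lies in every field in (a). In (b) we may take $-\zeta_\ell-\zeta_\ell^{-1}$. \qed

\end{document}
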